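\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Pee}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Haa}{\mathbb H}
\newcommand{\eR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Af}{\mathsf A_4}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title{The critical probability for Voronoi percolation\\ in the hyperbolic plane is $1/2-(c+o(1))\lambda^{-3/8}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p_c(\lambda)$ be the critical probability for Poisson--Voronoi percolation of intensity $\lambda$ on the hyperbolic plane. We show that $\lambda^{3/8}(1/2-p_c(\lambda))$ converges to a positive, finite constant as $\lambda\to\infty$. This sharpens the theorem of Hansen and M\"uller that $p_c(\lambda)\to1/2$.
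\end{abstract}

\section{Introduction and statement of result}

Take a Poisson point process of constant intensity $\lambda$ on the hyperbolic plane $\Haa^2$, form its Voronoi tessellation, and colour the cells independently, black with probability $p$ and white otherwise. \emph{Percolation} means that the black region has an unbounded component. The \emph{critical probability} $p_c(\lambda)$ is the infimum of those $p$ for which this has positive probability.

Benjamini and Schramm~\cite{BS01} proved that
\[ 0<p_c(\lambda)\le \frac12-\frac1{4\pi\lambda+2}, \]
and conjectured that $p_c(\lambda)$ tends to $1/2$, the Euclidean critical probability~\cite{BR}, as $\lambda\to\infty$. Hansen and M\"uller~\cite{HM} proved the conjecture. B\"uhler, Dembin, Radhakrishnan and Severo~\cite{BDRS} extended their result to a large class of manifolds of any dimension. Neither paper gives a rate of convergence, although at the other end of the range it is known that $p_c(\lambda)\sim\pi\lambda/3$ as $\lambda\to0$~\cite{HM24}. Here we determine the high-intensity asymptotics.

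\begin{theorem}\label{thm:main}
There is a constant $0<c_*<\infty$ such that
\[ p_c(\lambda)=\frac12-(c_*+o(1))\,\lambda^{-3/8}\qquad\text{as }\lambda\to\infty. \]
\end{theorem}

By~\cite{BS01} there are infinitely many unbounded black clusters precisely when $p_c<p<1-p_c$. This phase therefore has width $(2c_*+o(1))\lambda^{-3/8}$. Our proof does not give the value of $c_*$.

The exponent is easy to guess. The Euclidean correlation length is of order $\lambda^{-1/2}|p-1/2|^{-4/3}$, and it equals the radius of curvature when $|p-1/2|$ is of order $\lambda^{-3/8}$. The Euclidean facts behind this guess are now available, through the work of Vanneuville~\cite{Van} and three recent preprints of OpenAI~\cite{OA1,OA2,OA3} on Cardy's formula and near-critical universality for Voronoi percolation. We use these results as black boxes, and state what we need in Section~\ref{sec:eucl}.

The main difficulty is to carry such facts over to a curved surface. The coupling in~\cite{HM} absorbs the variation of the area element by changing $p$. Over a unit distance the area element varies by a constant factor, whereas we may change $p$ only by $O(\lambda^{-3/8})$. So we must show that curvature affects connections far less than a count of pivotal cells suggests. This is closely related to the density invariance conjecture of Benjamini and Schramm~\cite{BS98}. A cancellation of a similar kind, for the insertion of one randomly coloured point in the flat critical model, is proved in~\cite{OA3} using annulus SLE. Our method is different, and works throughout the near-critical window.

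\medskip
{\bf Sketch of the main ideas used in the proof.}
We write the metric as $dx^2+\vt^2$ for a one-form $\vt$. The surface is flat wherever $d\vt=0$, and a small lump of $d\vt$ is a dislocation. Moving a dislocation amounts to cutting the surface and inserting a thin strip. If the strip has relative width $h$, a pivotal count bounds the effect only by about $h^{1/4}$. However, the resulting surface does not depend on where we cut. An $m$-th finite difference in $h$ can thus be realised by $m$ separate cuts, all of which must be pivotal, and so it is very small. The argument behind Marchaud's inequality~\cite{Mar} then improves the bound on the first difference to $h^{9/10}$ (Lemma~\ref{lem:dipole}).

This is enough to gather $d\vt$, one dyadic scale at a time, into a number of dislocations that does not depend on $\lambda$. The surface is then flat outside small cores, and we can pass to the limit using the gluing theorem of Schramm and Smirnov~\cite{SS}. Approximating a curved surface by a flat one with dislocations is a known idea in elasticity, see~\cite{KM}. Our control of the accumulated error by four-arm bounds follows the stability arguments of~\cite{Kes,GPS}.

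Finally, as for Fuchsian groups~\cite{Lal}, we locate the critical point through the exponential decay rate $\gamma$ of the two-point function: the transition occurs at $\gamma=1$. We show that $\gamma$ crosses this value strictly on the scale $\lambda^{-3/8}$, and that the inequality $\gamma>1$ can be transferred from one sequence of intensities to any other.

\section{Notation and preliminaries}

Throughout, $c,C$ denote positive constants that may change from line to line.

\subsection{Ingredients from hyperbolic geometry}

We use Fermi coordinates, so that $\Haa^2$ is $\eR^2$ with the metric $dx^2+\cosh^2(x)\,dy^2$. The $y$-axis and the lines $\{y=\text{const}\}$ are geodesics, and translations in $y$ are isometries. The distance $r$ between $(x,0)$ and $(x',R)$ satisfies $\cosh r=\cosh x\cosh x'\cosh R-\sinh x\sinh x'$. Hence, for $R>0$ bounded away from zero,
\begin{equation}\label{eq:dist}
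r\ge |x|+|x'|+R-C .
\end{equation}
A hyperbolic circle of radius $r$ is covered by $Ce^r$ unit discs centred on it.

Squares and rectangles are always axis-parallel in the coordinates. We write $S(z,r)=z+[-r,r]^2$, and $A(z;r,R)$ for the closed annulus between $\partial S(z,r)$ and $\partial S(z,R)$. If $D$ is a square, $\kappa D$ is its dilation by $\kappa$ about its centre. We write $X^\varrho=\bigcup_{z\in X}S(z,\varrho)$.

\subsection{Colourings and events}

We call the Poisson points \emph{nuclei} and give them independent uniform marks in $[0,1]$. For $t\ge0$, a nucleus and its closed cell are \emph{$t$-black} if the mark is at most $1/2-t\lambda^{-3/8}$, and \emph{$t$-white} otherwise. We write $\Pee_{\lambda,t}$ for the hyperbolic model and put
\[ t_c(\lambda):=\lambda^{3/8}\bigl(1/2-p_c(\lambda)\bigr)>0. \]
Events that are preserved by adding black nuclei and deleting white ones are positively correlated. This is Harris' inequality, see~\cite{BR}.

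The event $\{X\lr Y\text{ in }W\}$ says that a black path in $W$ joins $X$ to $Y$. The event $\mathsf A_1(z;r,R)$ says that a black path crosses $A(z;r,R)$. The event $\Af(z;r,R)$ says that there are two such paths which are not joined by a black path in the annulus; this forces four alternating arms. Finally, $V_t(a,b)$ is the event that a $t$-black path in $\{|x|\le a\}$ joins $\{y\le-b\}$ to $\{y\ge b\}$.

\subsection{Near-critical Euclidean Voronoi percolation}\label{sec:eucl}

A \emph{quad} is a homeomorphic image of a square, with two opposite sides distinguished. Let $\Pee_\infty$ be the scaling limit of near-critical site percolation on the triangular lattice under the monotone coupling~\cite{GPS}, with its parameter multiplied by a suitable constant.

\begin{proposition}\label{prop:conv}
Let $\lambda_n\to\infty$. For $1\le i\le k$ let $t^i_n\to t^i$, and let $Q_n^i\to Q^i$ be uniformly convergent quads. In the Euclidean model of intensity $\lambda_n$, the joint law of the events that $Q_n^i$ has a $t_n^i$-black crossing converges to the law of the corresponding events for $Q^i,t^i$ under $\Pee_\infty$.
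\end{proposition}

Let us explain how this follows from the literature. Let $N_\lambda$ be the number of pivotal cells for crossing the unit square at $p=1/2$. The main theorem of~\cite{OA2} says that the values of $p-1/2$ at which rational polygonal quads become crossed, measured in units of $1/\Ee N_\lambda$, have the same joint limit law as on the triangular lattice. The main theorem of~\cite{OA3} says that $\lambda^{-3/8}\Ee N_\lambda$ has a positive, finite limit. Both assume Cardy's formula for Voronoi percolation, which is proved in~\cite{OA1}. The limiting thresholds have no atoms, by Russo's formula and the estimates of~\cite{Kes,Nol}, and crossing events are almost surely continuous in the quad~\cite[Lemma~5.1]{SS}. Sandwiching between rational polygonal quads and nearby parameters gives the stated form.

Note that zooming in on scale $s$ replaces $(\lambda,t)$ by $(\lambda s^2,ts^{3/4})$.

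\begin{proposition}[{\cite[Theorem 1.19]{SS}}]\label{prop:SS}
Fix $t$, a domain $D$, and a finite union $\Gamma$ of curves of finite length with finitely many double points. Under $\Pee_\infty$, the event that a given quad in $D$ has a $t$-black crossing can be approximated arbitrarily well in probability by Boolean combinations of finitely many such events for quads in $D\setminus\Gamma$.
\end{proposition}

The hypotheses of~\cite{SS} include the near-critical case, as is explained in Section~1.2 there.

\begin{proposition}\label{prop:arms}
For every $T$ there are $C,c>0$ such that, in the Euclidean model,
\[ \Pee(\mathsf A_1(z;r,R))\le C(r/R)^{c},\qquad \Pee(\Af(z;r,R))\le C(r/R)^{5/4} \]
whenever $\lambda^{-1/2}\le r\le R$, $tR^{3/4}\le T$ and $t\lambda^{-3/8}\le1/4$.
\end{proposition}

The first bound follows from~\cite{Tas} by monotonicity. At $t=0$, the four-arm probability from scale $1$ to scale $R$ at unit intensity is of order $R^{-5/4}$ by~\cite{OA3} (the main theorem and the calibration in Section~2). Quasi-multiplicativity, the stability of arm probabilities below the correlation length, and the scaling relation for that length~\cite[Propositions~1.6 and~1.10, Theorem~1.11]{Van} then give the second bound.

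\begin{lemma}\label{lem:flat}
Fix $M>1$. There is $c>0$ such that
\begin{itemize}
\item[\bf(i)] $\Pee_\infty(V_t(s,Ms))\ge c$ if $ts^{3/4}\le1$;
\item[\bf(ii)] $\Pee_\infty(V_t(Ms,s))\to0$ as $ts^{3/4}\to\infty$;
\item[\bf(iii)] $\Pee_\infty(V_t(s,Ms)\setminus V_{t'}(Ms,s))\ge c(t'-t)s^{3/4}$ if $t<t'\le s^{-3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may take $s=1$. Parts (i) and (ii) are standard~\cite{Kes,Nol}. For (iii), take the triangular lattice with mesh $1/n$, and let $\alpha_n$ be the critical four-arm probability to distance $n$. Call a site in $S(0,1/2)$ special if, in the $t'$-colouring, it is white, has black arms in $\{|x|\le1\}$ to $y=\pm M$, and has white arms in $\{|y|\le1\}$ to $x=\pm M$. By near-critical arm separation and quasi-multiplicativity~\cite{Kes,Nol}, the number of special sites has mean of order $n^2\alpha_n$ and second moment of order $(n^2\alpha_n)^2$. So it is at least $cn^2\alpha_n$ with probability at least $c$. Given the $t'$-colouring, the special sites are $t$-black independently, each with probability of order $(t'-t)/(n^2\alpha_n)$. If one of them is $t$-black, the event in (iii) occurs.
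\end{proof}

\subsection{Voronoi percolation for a one-form}\label{sec:forms}

Fix $\Lambda>1$. A smooth form $\vt=f\,dx+g\,dy$ is \emph{admissible} if $|f|\le\Lambda$ and $1/\Lambda\le g\le\Lambda$. We identify $d\vt$ with the function $\partial_xg-\partial_yf$. Put
\[ \eps:=\lambda^{-1/2},\qquad \ell:=\eps\log(1/\eps). \]
The \emph{$\vt$-model} uses the metric $dx^2+\vt^2$ and nuclei of intensity $\lambda g\,dx\,dy$. A point is black if it has a nearest nucleus that is black and within distance $\ell$. On a bounded set this truncation changes nothing, with probability $1-o(1)$. We couple all these models by thinning one Poisson process. The colour of a point then depends only on that process and on $\vt$ within distance $C\ell$. We also allow a model to have some prescribed open squares \emph{painted} white.

If $d\vt=0$ on a rectangle, then $\vt=dY$ there. The \emph{chart} $(x,Y)$ is an isometry onto a subset of the Euclidean plane, and it is bi-Lipschitz in the coordinates with a constant depending only on $\Lambda$. We will also use the following elementary fact.
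\begin{equation}\label{eq:solve}
\parbox{.85\textwidth}{A smooth function $k$ with integral zero and support in a square of side $L$ equals $d\xi$ for a form $\xi$ supported in that square, with $|\xi|\le CL\|k\|_\infty$.}
\end{equation}

We consider two parameters $t,t'$ at once, and in Sections~\ref{sec:glue}--\ref{sec:merge} the event $\Af$ means that it occurs in at least one of the two colourings. We work below a dyadic scale $s_*$ with $\max(t,t')s_*^{3/4}\le T$. Here $s_*$ is small in terms of $T$ and $\Lambda$, and $\eps$ is small in terms of $s_*$. Constants may depend on $T$ and $\Lambda$, but not on $s_*,t,t'$ or $\eps$.

Let $D$ be a square of side much larger than $\ell$. Its \emph{pattern} records, for both colourings, which points of $\partial D$ are joined by black paths in $D$. A \emph{$D$-functional} is a $[0,1]$-valued function of this pattern and of the marked nuclei outside $\frac78D$. For two models that agree outside $\frac34D$, we let
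\[ \Delta_D:=\sup\{|\Ee F-\Ee'F|: F\text{ a $D$-functional}\}. \]
For such models, every $D'$-functional with $D\subseteq\frac78D'$ is a $D$-functional. So is $\{X\lr Y\text{ in }W\}$ when $D\subseteq W\setminus(X\cup Y)$, and so is $\Af$ for an annulus containing $D$ in its interior.

\begin{lemma}\label{lem:transfer}
Suppose two models agree outside $\frac34D$, where $D=S(z,r)$. If $R>2r$ and $F$ is an $S(z,R)$-functional, then $|\Ee F-\Ee'F|\le\Pee(\Af(z;2r,R))\,\Delta_D$.
\end{lemma}

\begin{proof}
Condition on the nuclei outside $\frac32D$. They determine the colouring of $A(z;2r,R)$ and are independent of the pattern of $D$. If $\Af(z;2r,R)$ fails, then a black path between points of $\partial S(z,R)$ can be rerouted within the annulus between its first and last visits to $S(z,2r)$. So in this case $F$ is determined by the conditioning. Otherwise we use that $F$ is a $D$-functional.
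\end{proof}

\section{Proofs}

\subsection{Locally flat surfaces}\label{sec:glue}

A \emph{polygon} is a finite union of closed rectangles whose boundary consists of disjoint simple closed curves. It may have holes and several components. A \emph{connection event} in a polygon $W$ is an event $\{I\lr J\text{ in }W\}$, where $I,J$ are disjoint finite unions of segments of $\partial W$. In the next lemma we use one colouring, and allow any truncation ranges $\ell_n\to0$ with $\lambda_n\ell_n^2/\log\lambda_n\to\infty$.

\begin{lemma}\label{lem:glue}
Let $U$ be open, $\lambda_n\to\infty$ and $t_n\to t$. Let $\vt_n$ be admissible forms that are closed on $U$ and converge weakly on $U$, and use no paint in $U$. Then the probability of any Boolean combination of connection events in polygons contained in $U$ converges. The limit depends only on $t$ and on the weak limit of $\vt_n$.
\end{lemma}

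\begin{proof}
The last assertion follows from convergence, by interleaving two sequences. On each rectangle in $U$ the suitably normalised charts converge uniformly, since they are uniformly Lipschitz.

Fix a square grid so fine that all cells near the given polygons have closure in $U$. Call an event \emph{tame} if, for every $\zeta>0$, it agrees with a fixed Boolean combination of crossing events of quads inside the open cells, up to probability $\zeta+o(1)$. Crossing events in one cell converge jointly by Proposition~\ref{prop:conv}, and those in different cells are independent for large $n$. Hence tame events have convergent probabilities. Tameness is preserved by Boolean operations and by approximation in probability, so it suffices to show that connection events are tame.

Suppose first that $W$ has no holes and is small enough to lie in a rectangle in $U$. A connection event in $W$ is a finite union of quad crossings. It is tame by Propositions~\ref{prop:conv} and~\ref{prop:SS}, with $\Gamma$ the image of the grid under the limiting chart.

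For general $W$, choose $x_1<x_2$ such that no vertex of $W$ and no endpoint of $I$ or $J$ has its first coordinate in $[x_1,x_2]$. Put
\[ W_1=W\cap\{x\le x_2\},\qquad W_2=W\cap\{x\ge x_1\},\qquad W_{12}=W_1\cap W_2. \]
We show that $\{I\lr J\text{ in }W\}$ is tame if all connection events in these three polygons are. Repeated vertical and horizontal cuts then reduce the lemma to the first case.

Call a finite union $\Sigma\subseteq U$ of segments \emph{$(\rho,\rho')$-regular} if the following holds: any two black paths of diameter at least $\rho$ that meet $\Sigma$ at points at most $3\rho'$ apart are joined by a black path within distance $\rho$ of $\Sigma$. Cover $\Sigma$ by $O(1/\rho')$ squares and apply Proposition~\ref{prop:arms} in charts. For small $\rho$ this gives
\begin{equation}\label{eq:regular}
\Pee(\Sigma\text{ is not $(\rho,\rho')$-regular})\le C(\rho')^{1/4}\rho^{-5/4}+o(1).
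\end{equation}

Choose small scales $\rho_0\gg\rho_1\gg\rho_2\gg\rho_3$, in this order. Let $\Sigma$ be $W\cap\{x\in\{x_1,x_2\}\}$ with the $2\rho_1$-neighbourhoods of its endpoints removed. With probability as close to one as we like, $\Sigma$ is both $(\rho_1,\rho_2)$- and $(\rho_2,\rho_3)$-regular, and no black path runs from a removed part to distance $\rho_0$. Assume that this is so.

Divide $\Sigma$ into segments of length at most $\rho_3$, which we call \emph{gates}. A gate is \emph{active} if a black crossing of $W_{12}$ between the lines $x=x_1$ and $x=x_2$ ends in it. Form a graph whose vertices are $I$, $J$ and the active gates. Two gates at distance at most $\rho_2$ are adjacent. Two vertices at distance more than $\rho_2$ are adjacent if they are connected in one of $W_1,W_2,W_{12}$ and the gates among them lie on the boundary of that polygon. The graph is determined by connection events in the three polygons.

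By regularity, a path from $I$ to $J$ in the graph gives a black path in $W$. Conversely, take a black path from $I$ to $J$ in $W$, and list its successive crossings of $W_{12}$. If there are none, the path lies in $W_1$ or in $W_2$. Otherwise the crossings alternate in direction, and both ends of each lie in active gates, which are adjacent. The path from the start of one crossing to the end of the next stays in one $W_i$ and has both ends on its boundary. The same holds from $I$ to the end of the first crossing, and from the start of the last crossing to $J$. Hence $I$ and $J$ are connected in the graph.
\end{proof}

We deduce that a few weak dislocations do not spoil the four-arm bound.

\begin{lemma}\label{lem:apriori}
There is a constant $K\ge100$ such that for every $k$ there is $\zeta>0$ with the following property. Suppose that $\eps\le\zeta$, $\ell\le\zeta r$, $Kr\le s_*$ and $\int_{S(z,Kr)}|d\vt|\le\zeta r$. Suppose also that in $A(z;3r,(K-1)r)$, the support of $d\vt$ and the paint are confined to $k$ squares of side $\zeta r$. Then
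\[ \Pee\bigl(\Af(z;3r,(K-1)r)\bigr)\le\tfrac12K^{-6/5}. \]
\end{lemma}

\begin{proof}
It suffices to prove half this bound for one colouring. Take a sequence of models $\Pee_n$ satisfying the hypotheses with $\zeta\to0$, and zoom in so that $z=0$ and $r=1$. Along a subsequence, $t_n$ converges, the $k$ squares shrink to a finite set $Z$, and $\vt_n$ converges weakly on $S(0,K)$ to a closed form $dY$. Let $\Pee_n'$ be the unpainted models, with the same parameters, given by mollifications of $dY$ that converge to it.

Choose $r_1\in(4,5)$ and $r_2\in(K/2,K-2)$ so that $Z$ misses the boundary of $A(0;r_1,r_2)$. The models $\Pee_n'$ have bi-Lipschitz charts on $S(0,K-1)$. So $\Pee'_n(\Af(0;r_1,r_2))\le CK^{-5/4}+o(1)$ by Proposition~\ref{prop:arms}, with $C$ independent of $K$. As $5/4>6/5$, it is enough to prove that
\begin{equation}\label{eq:ap}
\limsup\Pee_n(\Af(0;3,K-1))\le\limsup\Pee_n'(\Af(0;r_1,r_2)).
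\end{equation}

Let $W$ be $A(0;r_1,r_2)$ with squares of radius $\rho$ around the points of $Z$ removed. Let $B$ be the event that a black path runs from one of these squares to a small fixed distance $\rho_0$. By Lemma~\ref{lem:glue} its probability has the same limit for both sequences, and this limit is at most $C(\rho/\rho_0)^c$. Divide $\Sigma=\partial S(0,r_1)$ into gates as before. Let $E$ be the event that two gates at distance more than $\rho_2$ are both connected in $W$ to $\partial S(0,r_2)$, but not to each other.

If $\Af(0;3,K-1)$ occurs, $B$ fails and $\Sigma$ is regular at both pairs of scales, then $E$ occurs. Also, $E\setminus B\subseteq\Af(0;r_1,r_2)$. By Lemma~\ref{lem:glue}, $E$ has the same limiting probability for both sequences. Together with~\eqref{eq:regular} this gives~\eqref{eq:ap}.
\end{proof}

The annuli $A(z;2r_j,Kr_j)$ with $r_j=K^jr_0$ are coloured independently when $r_0\gg\ell$. So bounds of the above kind multiply, and we obtain the following consequence. Suppose $w\gg\ell$, that $\int_{S(z,R)}|d\vt|\le Cw$, and that in $S(z,R)$ the support of $d\vt$ and the paint are confined to a bounded number of squares of side $Cw$. Then
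\begin{equation}\label{eq:four}
\Pee(\Af(z;r,R))\le C(r/R)^{6/5}\qquad(w\le r\le R\le s_*).
\end{equation}

\subsection{Very small changes of the metric}

From now on $\delta:=1/200$.

\begin{lemma}\label{lem:micro}
Let $D$ be an unpainted square of side $n\eps\le1$, where $n\ge\eps^{-\delta^2}$, and let $\sigma\ge\eps$. Suppose that $\vt,\vt'$ agree outside $\frac34D$, and that on $D$ both are uniformly within $\sigma$ of one closed admissible form. Then $\Delta_D\le C\sigma n^9$.
\end{lemma}

\begin{proof}
Work in the chart of the closed form, rescaled by $1/\eps$. Put $L=\log(1/\eps)$ and $\tau=\sigma n$; we may assume $\tau<1$. For points of $\frac78D$ at distance at most $CL$, the squared distances in either model differ from the Euclidean ones by at most $C\sigma L^2<\tau/2$. We claim that, except with probability $C\sigma n^9$, the following hold in $D$.
\begin{itemize}
\item[(a)] The two models have the same nuclei, and every disc of radius $L/2$ contains at least three.
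\item[(b)] No two nuclei are within distance $\sqrt\tau$.
\item[(c)] There is no point whose squared distances to four distinct nuclei differ by at most $\tau$.
\end{itemize}
Only (c) needs comment. If it fails for $z_1,\dots,z_4$, then the determinant with rows $(1,z_i,|z_i|^2)$ is $O(\tau n^2)$. If the triangle $z_1z_2z_3$ has area $a$, this confines $z_4$ to an annulus of area $O(\tau n^2/a)$. The triples with area at most $a$ have volume $O(an^4)$. Summing over dyadic $a$, the expected number of such quadruples is $O(\tau n^6\log(n^2/\tau))=O(\sigma n^8)$.

Assume (a)--(c), and suppose that the $\vt$-cells of $z$ and $z'$ meet at a point of $\frac{13}{16}D$. The function
\[ \psi(u):=\min_{z''\ne z,z'}|u-z''|^2-\max\bigl(|u-z|^2,|u-z'|^2\bigr), \]
where $z''$ runs over the nuclei in $D$, is a minimum of affine functions. It is at least $-\tau$ at that point. By (a), the convex set $\{\psi\ge-\tau\}$ lies within distance $CL$ of $z$. Let $u^*$ be an extreme point of the set where $\psi$ is maximal. At least three of the affine functions attain the minimum at $u^*$, and they involve at least four nuclei. So $\psi(u^*)>\tau$ by (c).

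Together with (b), this shows that $|u-z''|^2-|u-z|^2>\tau$ for all $u\in[z,u^*]$ and all $z''\ne z,z'$. The same holds with $z'$ in place of $z$. Hence the broken line $z\,u^*z'$ lies in the union of the $\vt'$-cells of $z$ and $z'$.

Each point of a cell is joined to its nucleus by a geodesic within the cell. So the portions of a $\vt$-black path in $\frac{13}{16}D$ can be replaced, cell by cell, by $\vt'$-black paths in $D$ with the same endpoints. By symmetry the two patterns of $D$ coincide.
\end{proof}

\subsection{Moving a dislocation}

Let $s_0$ be the dyadic number in $[\eps^{1-\delta},2\eps^{1-\delta})$. For $s_0\le s\le s_*$ and $s\le h\le1$, put
\[ \hat h:=\max(h,\eps/s),\qquad w:=s\hat h^{1-\delta},\qquad v:=s\hat h^{1-2\delta},\qquad \sigma:=sh/w . \]
Then $w\ge\eps^{1-\delta^2}$, $\hat h\le h^\delta$ and $\eps\le\sigma\le h^\delta$. Both $w$ and $\sigma$ are nondecreasing in $h$. We write $\rho(s)$ for the value of $w$ at $h=s$.

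Let $D=S(z,s/4)$ and $z_\pm=z\pm(s/8,s/8)$; the other diagonal is treated in the same way. An \emph{$h$-dipole} is a smooth form $\omega$ supported in $\frac34D$ such that
\begin{itemize}
\item $|\omega|\le C\sigma$, and $\int|\omega|\,dy\le Csh$ along every vertical line;
\item $d\omega$ is supported within distance $Cw$ of $z_\pm$, and $|d\omega|\le C\sigma/w$.
\end{itemize}
Its \emph{flux} is the integral of $d\omega$ near $z_-$.

Let $\varphi_w$ be a fixed smooth bump of integral one, rescaled to have support in $S(0,w)$. For a path $\gamma=(\gamma_1,\gamma_2)$ define the \emph{tube}
\[ \omega_\gamma(u):=\int\varphi_w(u-\gamma(\theta))\,\bigl(\gamma_1'(\theta)\,dy-\gamma_2'(\theta)\,dx\bigr)\,d\theta . \]
Tubes add under concatenation, and $d\omega_\gamma$ is the bump at the start of $\gamma$ minus the bump at its end. If $\gamma$ is a broken line from $z_-$ to $z_+$ with slopes in $[1/2,3/2]$, then $sh\,\omega_\gamma$ is an $h$-dipole of flux $sh$.

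\begin{lemma}\label{lem:dipole}
Let $\vt$ be admissible with constant $\Lambda/2$, and let $D$ be unpainted. Suppose that in $D$ the function $d\vt$ is supported within distance $C\rho(s)$ of $z_\pm$ and is bounded by $Cs^2/\rho(s)^2$. Then, for every $s$-dipole $\omega$, the models for $\vt$ and $\vt+\omega$ satisfy $\Delta_D\le Cs^{9/10}$.
\end{lemma}

\begin{proof}
Fix a $D$-functional $F$, and write $F[\omega]$ for its expectation in the $(\vt+\omega)$-model. We consider $s\le h\le h_1$, where $h_1$ is a small constant, so that all forms below are admissible. Along every vertical line in $D$ we have $\int|d\vt|\,dy\le Cs^2/\rho(s)\le C\sigma$. Integrating $d\vt$ vertically shows that $\vt$ is within $C\sigma$ of a closed form on $D$.

\emph{Step 1: changes near the endpoints.} Let $\omega$ be an $h$-dipole, and let $\xi$ be supported within distance $Cv$ of $z_\pm$, with $|\xi|\le C\sigma$. We claim that
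\begin{equation}\label{eq:core}
|F[\omega+\xi]-F[\omega]|\le Ch .
\end{equation}
Treat the two endpoints in turn, using Lemma~\ref{lem:transfer} and~\eqref{eq:four}. If $\hat h=h$, the change is at most $C(v/s)^{6/5}\le Ch$. If $\hat h=\eps/s$, we also use Lemma~\ref{lem:micro}, and obtain the bound
\[ C\sigma(v/\eps)^9(v/s)^{6/5}=Ch\,\hat h^{\,\delta-1-18\delta+\frac65(1-2\delta)}\le Ch . \]

\emph{Step 2: only the flux matters.} Let $\omega,\omega'$ be $h$-dipoles with the same flux. We claim that
\begin{equation}\label{eq:flux}
|F[\omega]-F[\omega']|\le Ch .
\end{equation}
By~\eqref{eq:solve} there is a form $\xi$, supported within distance $Cw$ of $z_\pm$, with $d\xi=d\omega'-d\omega$ and $|\xi|\le C\sigma$. Then $\omega'-\omega-\xi=d\chi$ for a function $\chi$ supported in $\frac34D$. Integrating vertically gives $|\chi|\le Csh\le Cw$.

Let $\Psi(x,y)=(x,y')$ move each point along its vertical line through the signed $(\vt+\omega)$-length $\chi(x,y)$. Differentiating this definition gives
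\[ \Psi^*(\vt+\omega)=\vt+\omega+d\chi+\xi',\qquad \xi'=-\Bigl(\int_y^{y'}d(\vt+\omega)(x,\theta)\,d\theta\Bigr)dx . \]
The form $\xi'$ is supported within distance $Cw$ of $z_\pm$, and $|\xi'|\le C\sigma$. Both forms have positive $dy$-coefficient, so $\Psi$ is a diffeomorphism. It preserves $x$ and is the identity outside $\frac34D$. It is therefore an isometry between the two models, and $F[\omega]=F[\omega'-\xi+\xi']$. Now~\eqref{eq:flux} follows from~\eqref{eq:core}.

\emph{Step 3: high-order differences are small.} Let the dipole in the lemma have flux $\kappa s^2$, so that $|\kappa|\le C$. Let $G(h):=F[\kappa sh\,\omega_\gamma]-F[0]$, where $\gamma$ is the segment from $z_-$ to $z_+$ and the tube has width $w=w(h)$. By~\eqref{eq:flux} it suffices to bound $G(s)$.

Put $m:=5/\delta^2$. Fix $2^{m-1}$ broken lines $\gamma_i$ from $z_-$ to $z_+$, with slopes in $[1/2,3/2]$, each bending once at a different point on the vertical line through $z$. A point of $\gamma_i$ at distance $r$ from $\{z_-,z_+\}$ is at distance at least $cr$ from all the other lines. Remove from each line the parts within distance $v$ of $z_\pm$, and let $\omega_i$ be $\kappa sh$ times the tube of what remains. Put $G_h(j):=F[\omega_1+\dots+\omega_j]$. By Steps 1 and 2, the sum of any $j$ of the $\omega_i$ gives the value $G_h(j)+O(h)$, and
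\begin{equation}\label{eq:Gh}
G_h(2^i)-G_h(0)=G(2^ih)+O(h)\qquad(0\le i<m).
\end{equation}

Hence, up to $O(h)$, the $m$-th forward difference of $G_h$ at $j$ equals the mixed difference
\[ \sum_{H\subseteq\{j+1,\dots,j+m\}}(-1)^{m-|H|}\,F\Bigl[\sum_{i\le j}\omega_i+\sum_{i\in H}\omega_i\Bigr]. \]
Cut each of these $m$ truncated lines into pieces of length between $w$ and $2w$, and add the pieces in their order along the line. The mixed difference becomes a sum over choices of one piece $P_i$ from each line. Each term is a mixed difference with respect to adding the chosen pieces, with all earlier pieces present.

Let $r(P)\ge v$ be the distance from $P$ to $\{z_-,z_+\}$. Surround each $P_i$ by an annulus with radii $Cw$ and $c\,r(P_i)$. These $m$ annuli are coloured independently, and their colourings are the same in all $2^m$ coupled models. If $\Af$ fails in the $i$-th annulus, then adding $P_i$ never changes $F$, and the alternating sum vanishes. Inside the $i$-th outer square the form is closed except near the two ends of the partial tube, so~\eqref{eq:four} applies. The whole sum is therefore at most
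\[ C\prod_{i}\sum_{P_i}\Bigl(\frac{w}{r(P_i)}\Bigr)^{6/5}\le C\Bigl(\frac wv\Bigr)^{m/5}=C\hat h^{1/\delta}\le Ch . \]
So the $m$-th differences of $G_h$ are $O(h)$.

\emph{Step 4: back to the first difference.} Write $\prod_{k=1}^{m-1}(X-2^k)=\sum_i a_iX^i$. Substituting $Z=e^\theta$ shows that the polynomial $\sum_ia_i(Z^{2^i}-1)$ vanishes to order $m$ at $Z=1$, so it is divisible by $(Z-1)^m$. Thus $\sum_ia_i(G_h(2^i)-G_h(0))$ is a fixed linear combination of $m$-th differences of $G_h$. By Step 3 and~\eqref{eq:Gh},
\[ \sum_ia_i\,G(2^ih)=O(h). \]

In other words, the bounded sequence $u_j=G(2^js)$ satisfies $\prod_{k=1}^{m-1}(\mathsf S-2^k)u_j=O(2^js)$, where $\mathsf S$ is the shift in $j$. This holds up to an index $J$ with $2^Js$ of constant order. Now if a bounded sequence satisfies $q_{j+1}-2^kq_j=O((2^js)^{9/10})$ for some $k\ge1$, then solving backwards from $J$ gives $q_j=O((2^js)^{9/10})$. Applying this $m-1$ times gives $G(s)=u_0=O(s^{9/10})$.
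\end{proof}

\subsection{Concentrating the curvature}\label{sec:merge}

Fix a bounded region of $\Haa^2$. Let $\vt_H=g\,dy$, where $g$ is smooth and positive, equals $\cosh x$ on a neighbourhood of the region, and equals $1$ outside a compact set. On the region, the $\vt_H$-model agrees with the hyperbolic model with probability $1-o(1)$. We take $\Lambda$ large in terms of $g$, and let constants depend on $g$.

Consider the dyadic squares of sides $s_0,\dots,s_*$ inside a fixed box that contains the region and the support of $d\vt_H$ well in its interior. For such a square $Q$, with side $s$ and centre $z_Q$, put $\varphi_Q:=\varphi_{\rho(s)}(\cdot-z_Q)$. Its \emph{core} is the open square of radius $2\rho(s)$ around $z_Q$. Take a smooth partition of unity $(\chi_Q)$ indexed by the squares of side $s_0$, with $\chi_Q$ supported in $1.1Q$. Put $b_Q:=\int\chi_Q\,d\vt_H$ for these squares, and extend additively to larger ones. Then $|b_Q|\le Cs^2$.

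To \emph{merge} a square $Q$ of side $s$ means to add the following to the current form.
\begin{itemize}
\item If $s=s_0$, we add a form $\beta_Q$ supported in $1.1Q$ with $d\beta_Q=b_Q\varphi_Q-\chi_Q\,d\vt_H$. By~\eqref{eq:solve} we can take $|\beta_Q|\le Cs_0^3/\rho(s_0)^2\le C\eps^{1-3\delta}$.
\item If $s>s_0$, then for each of the four children $Q'$ we add an $s$-dipole $\omega_{Q'}$ with $d\omega_{Q'}=b_{Q'}(\varphi_Q-\varphi_{Q'})$. It is $b_{Q'}$ times the tube from $z_Q$ to $z_{Q'}$, corrected near $z_{Q'}$ by~\eqref{eq:solve}.
\end{itemize}
A square may be merged only after its children. A \emph{state} is a set of merged squares obeying this rule. Its model uses $\vt_H$ plus the added forms, and we paint the core of every maximal merged square of side at least $\sqrt\eps$. Each maximal merged square $Q$ contributes just $b_Q\varphi_Q$ to $d\vt$. If all merged squares have side at most $s$, the form is uniformly within $Cs^\delta$ of $\vt_H$.

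\begin{lemma}\label{lem:step}
Merging one square $Q$ of side $s$, in any state, has $\Delta_{2Q}\le Cs^{9/10}$.
\end{lemma}

\begin{proof}
Let $s>s_0$. Unpaint the cores of the children, add the four dipoles one at a time, and paint the core of $Q$, as applicable. Each dipole satisfies the hypotheses of Lemma~\ref{lem:dipole}, in a square contained in $\frac34Q$ that avoids the cores of the other three children. Paint is involved only if $s\ge\sqrt\eps$. In that case $\rho(s)=s^{2-\delta}$, and each change of paint costs at most $C(\rho(s)/s)^{6/5}\le Cs$, by Lemma~\ref{lem:transfer} and~\eqref{eq:four}.

Let $s=s_0$. No merged square contains $Q$ beforehand. The dipoles added in a square of side $s'$ stay at distance $cs'$ from its boundary, so only those with $s'\le Cs_0$ meet $2Q$. For the same reason there is no paint in $2Q$. Hence, before and after merging, the form is within $C\eps^{1-3\delta}$ of a constant form on $2Q$. Lemma~\ref{lem:micro} gives $\Delta_{2Q}\le C\eps^{1-12\delta}\le Cs_0^{9/10}$.
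\end{proof}

\begin{lemma}\label{lem:state}
Let $100s_0\le r\le s_*/K$. In every state in which $z$ is not interior to a merged square of side greater than $r$,
\[ \Pee(\Af(z;2r,Kr))\le K^{-6/5}. \]
Consequently, merging a square $Q$ of side $s$ changes the expectation of an $S(z_Q,R)$-functional, where $2s<R\le s_*$, by at most
\begin{equation}\label{eq:cost}
Cs^{9/10}(s/R)^{6/5}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose the first assertion holds in the state obtained just after merging $Q$. Apply it with $z=z_Q$ at the radii $100sK^j$, and use independence. This gives $\Pee(\Af(z_Q;2s,R))\le C(s/R)^{6/5}$. Then~\eqref{eq:cost} follows from Lemmas~\ref{lem:transfer} and~\ref{lem:step}.

We prove the first assertion by downward induction on the number of merged squares. Let $s'$ be dyadic with $r/200<s'\le r/100$. Starting from the given state, merge all squares of side $s'$ in $A(z;\frac52r,(K-\frac12)r)$, together with their descendants, unless they are already merged. Each step leads to a strictly larger state, so by induction~\eqref{eq:cost} applies to it with $R=r/4$. The probability of $\Af(z;2r,Kr)$ therefore changes by at most
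\[ \sum_{\text{dyadic }s\le s'}C(Kr/s)^2s^{9/10}(s/r)^{6/5}\le Cr^{9/10}\le\tfrac12K^{-6/5}, \]
because $s_*$ is small.

In the resulting state, a maximal merged square whose core meets $S(z,Kr)$ has side at most $3Kr$, by the assumption on $z$. So $\int_{S(z,Kr)}|d\vt|\le Cr^2$. In $A(z;3r,(K-1)r)$, the support of $d\vt$ and the paint are confined to cores of squares with sides between $s'$ and $3Kr$. Their number is bounded in terms of $K$. Their radii are small compared with $r$, since $\rho(s)/s$ is uniformly small when $s_*$ and $\eps$ are. Lemma~\ref{lem:apriori} bounds the four-arm probability in this state by $\frac12K^{-6/5}$, which completes the induction.
\end{proof}

\subsection{Connection probabilities in the hyperbolic plane}

Write $\Pee^H$ for the $\vt_H$-model, and $\Pee^s$ for the state in which exactly the squares of side at most $s$ are merged. Let $\mathcal E(a,b)$ be one of the three events
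\begin{equation}\label{eq:three}
V_t(a,b),\qquad V_{t'}(b,a)^c,\qquad V_t(a,b)\setminus V_{t'}(b,a).
\end{equation}
Let $E(\theta)$ be either $\mathcal E(a+\theta,b-\theta)$ or $\{X^\theta\lr Y^\theta\text{ in }W^\theta\}$. In the second case $X,Y,W$ are compact, and $X^\theta,Y^\theta$ are disjoint for the values of $\theta$ considered. In both cases $E(\theta)$ increases with $\theta$.

\begin{lemma}\label{lem:rounds}
Let $10s\le\varrho\le s_*$. Suppose the events $E(\theta)$, $0\le\theta\le7\varrho$, depend only on the colouring of a square of side $L\ge\varrho$. Then
\[ \Pee^H(E(0))\le\Pee^s(E(7\varrho))+CL^2s^{1/10}\varrho^{-6/5}, \]
and the same holds with $\Pee^H$ and $\Pee^s$ interchanged.
\end{lemma}

\begin{proof}
The event $E(\theta)$ is defined by at most six sets, whose boundaries move at unit speed with $\theta$. So each square of side $s$ can be assigned a $j\in\{1,\dots,7\}$ for which it is at distance at least $\varrho/3$ from all the boundaries of $E(j\varrho)$. For each of its subsquares $Q$, the event $E(j\varrho)$ is then an $S(z_Q,\varrho/4)$-functional. (A square inside a target set plays no role, since a path can be stopped at its boundary.)

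For $j=1,\dots,7$ in turn, enlarge the event to $E(j\varrho)$, and then merge the squares assigned to $j$ together with their descendants. By~\eqref{eq:cost} the total cost is at most $\sum_{s'\le s}C(L/s')^2(s')^{9/10}(s'/\varrho)^{6/5}$, summed over dyadic $s'$. This is the stated error. For the reverse inequality, unmerge the squares instead.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $X,Y,W\subseteq\Haa^2$ be compact, with $X\cap Y=\emptyset$, and let $\varrho>0$. If $\lambda_n,\lambda_n'\to\infty$ and $t_n,t_n'\to t$, then
\[ \limsup\Pee_{\lambda_n,t_n}(X\lr Y\text{ in }W)\le\liminf\Pee_{\lambda_n',t_n'}(X^\varrho\lr Y^\varrho\text{ in }W^\varrho). \]
\end{proposition}

\begin{proof}
We may assume $\varrho$ is small. Fix a much smaller dyadic $s$. As $\eps\to0$, the forms of $\Pee^s$ converge uniformly. Indeed, each $b_Q$ converges, each $\rho(s')$ is eventually constant, and the forms added in squares of side at most $s'$ contribute $O((s')^\delta)$. For small $\eps$ the painted cores are fixed, and the form is closed outside the concentric squares of half their size.

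Choose polygons $X',Y',W'$ in general position, lying between the $\varrho/3$- and $2\varrho/3$-enlargements of $X,Y,W$. Under $\Pee^s$, the event $\{X'\lr Y'\text{ in }W'\}$ is a connection event in the polygon obtained from $W'$ by removing the cores and the interiors of $X'$ and $Y'$. By Lemma~\ref{lem:glue} its probability has the same limit along both sequences. Lemma~\ref{lem:rounds}, applied with $\varrho/21$ once in each direction, proves the inequality up to an error $O(s^{1/10})$. Now let $s\to0$.
\end{proof}

We also need a quantitative comparison with the flat model at small scales.

\begin{lemma}\label{lem:cross}
For every $T$ there is $C$ such that, for all sufficiently small dyadic $s$, all $t,t'\le Ts^{-3/4}$ and each event in~\eqref{eq:three}, the hyperbolic model satisfies
\[ \liminf_{\lambda\to\infty}\Pee\bigl(\mathcal E(100s,10^4s)\bigr)\ge\Pee_\infty\bigl(\mathcal E(s/8,10^5s)\bigr)-Cs^{9/10}. \]
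\end{lemma}

\begin{proof}
Take $s_*=16s$, replacing $T$ by $8T$. The cores of $\Pee^s$ avoid the cross $\{\min(|x|,|y|)\le s/4\}$, so the form is closed there. On the part of the cross in $S(0,10^6s)$ it is within $Cs^\delta$ of $dy$. It therefore has a chart there that moves points by at most $s/100$. By Proposition~\ref{prop:conv},
\[ \liminf\Pee^s\bigl(\mathcal E(s/5,2\cdot10^4s)\bigr)\ge\Pee_\infty\bigl(\mathcal E(s/8,10^5s)\bigr). \]
Now apply Lemma~\ref{lem:rounds} with $\varrho=10s$ and $L=10^5s$.
\end{proof}

\subsection{The decay rate of the two-point function}

We now work in $\Haa^2$ without truncation, and discs and distances are hyperbolic. Fix $T$, let $0\le t\le T$, and let $\lambda$ be large in terms of $T$. Constants are uniform in $t$ and $\lambda$.

By Lemmas~\ref{lem:flat}(i) and~\ref{lem:cross}, any sufficiently small rectangle of the shape in Lemma~\ref{lem:cross} has a long black crossing with probability bounded below. We can chain isometric copies using Harris' inequality. Thus, for any fixed network of curves and any fixed tubes around them, black crossings and circuits follow the network with probability at least $c$. The same holds for white, since $p\le1/2$. We refer to this as \emph{RSW}.

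Let $\tau(r)=\tau_{\lambda,t}(r)$ be the probability that a black path joins two given closed unit discs whose centres are at distance $r$. Gluing with black circuits around the discs gives $\tau(r+r')\ge c\,\tau(r)\tau(r')$, and also $\tau(r')\ge c\,\tau(r)$ when $|r-r'|\le1$. Hence
\begin{equation}\label{eq:gamma}
\gamma=\gamma_{\lambda,t}:=-\lim_{r\to\infty}\frac{\log\tau(r)}{r}\ \text{ exists},\qquad \gamma\le C,\qquad \tau(r)\le Ce^{-\gamma r}.
\end{equation}

\begin{lemma}\label{lem:one}
If $\gamma>1$, then almost surely there is no percolation. If $\gamma<1$, then percolation has positive probability.
\end{lemma}

\begin{proof}
A unit disc is connected to distance $r$ with probability at most $Ce^r\tau(r)$, which gives the first statement.

For the second we use the second moment method on a tree, as in~\cite{Lyo}. In the upper half-plane model, take the root $(0,1)$. Give the vertex $(\theta,b^{-n})$ the children $(\theta+jb^{-n-1},b^{-n-1})$ for $0\le j<b/2$, where $b$ is a large even integer. Every edge has length $\log b+O(1)$. Call an edge open if the unit discs at its ends are joined by a black path, and each is surrounded by a black circuit within distance $2$ of its centre. As $\gamma<1$, we can choose $b$ so that every edge is open with probability greater than some $q>2/b$.

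This remains true if, for a large $w$, we require the paths to stay within distance $w$ of the edge and to be black in the colouring truncated at range $w$. The edge events are then still increasing, and they have finite range.

Let $\pi(z)$ be the probability that the path from the root to $z$ is open. Suppose $z,z'$ are in generation $n$, with last common ancestor in generation $k$. The part of the path to $z'$ beyond generation $k+m$ is at distance at least $(m-1)\log b-C$ from the whole path to $z$. For a suitable constant $m$ the two are independent. By Harris' inequality, both paths are therefore open with probability at most $\pi(z)\pi(z')q^{-k-m}$. The sum of $(b/2)^{-n}/\pi(z)$ over the vertices $z$ of generation $n$ with an open path has mean one. Its second moment is at most $q^{-m}\sum_k(qb/2)^{-k}<\infty$. So an infinite open path exists with positive probability, and it gives an unbounded black cluster.
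\end{proof}

Let $u(R)=u_{\lambda,t}(R)$ be the probability that a black path crosses the strip $\{0\le y\le R\}$ between its two boundary geodesics.

\begin{lemma}\label{lem:strip}
For fixed $R>0$ we have $u(R)\ge e^{-\gamma(R+1)}-o(1)$ as $\lambda\to\infty$, uniformly in $t\le T$. There is $\gamma_0>0$ such that $\gamma\ge\gamma_0$ for all large $\lambda$. For $R$ bounded away from zero and $w\ge0$, the probability of a crossing with an endpoint in $\{|x|\ge w\}$ is at most $Ce^{-\gamma R-\gamma_0w}$.
\end{lemma}

\begin{proof}
Enlarge the strip by a fixed amount in the $y$-direction on both sides. A point $(x,y)$ of the original strip is at distance at least $c(1+|x|)$ from the new boundary. By a union bound, with probability $1-o(1)$ every such point has a nucleus closer than that boundary. In that case the nuclei in the enlarged strip determine the colouring of the original one.

Use the enlargement $1/2$. The event that the strip is crossed or this density condition fails depends only on the enlarged strip, and it has probability $u(R)+o(1)$. Considering $n$ consecutive enlarged strips gives $\tau(n(R+1)+2)\le(u(R)+o(1))^n$. Letting $n\to\infty$ proves the first assertion.

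For a certain $R_0$, the two boundary geodesics are opposite sides of a regular ideal quadrilateral. Almost surely, a black path between them and a white path between the other two sides cannot both exist. By symmetry $u(R_0)\le1/2$, which gives the second assertion.

Finally, cover the boundary geodesics by unit discs centred at integer values of $x$. If $r_{ij}$ is the distance from $(i,0)$ to $(j,R)$, then
\begin{equation}\label{eq:union}
u(R)\le\sum_{i,j\in\mathbb Z}\tau(r_{ij}).
\end{equation}
Restrict the sum to the relevant endpoints, and use~\eqref{eq:dist} and~\eqref{eq:gamma}.
\end{proof}

\begin{lemma}\label{lem:strict}
For $0\le t<t'\le T$ there is $\eta>0$ such that, for all large $\lambda$, the inequality $\gamma_{\lambda,t}\ge1$ implies $\gamma_{\lambda,t'}\ge1+\eta$.
\end{lemma}

\begin{proof}
Write $\gamma'=\gamma_{\lambda,t'}$. Constants in this proof may depend on $t,t'$, but not on the large integer $R$ used below. Since $3/4<9/10$, Lemmas~\ref{lem:flat}(iii) and~\ref{lem:cross} provide a small $a<1/200$ such that
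\begin{equation}\label{eq:D}
\Pee(D^+\cap D^-)\ge c,\qquad\text{where } D^+=V_t(a,100a),\quad D^-=V_{t'}(100a,a)^c .
\end{equation}

For each multiple $i$ of $10$ in $[10,R-10]$, let $E_i$ be the event that
\begin{itemize}
\item the strip $\{0\le y\le R\}$ has a $t$-black crossing;
\item the strips $\{0\le y\le i-2\}$ and $\{i+2\le y\le R\}$ have $t'$-black crossings;
\item the strip $\{|y-i|\le5a\}$ has no $t'$-black crossing.
\end{itemize}
These events are disjoint. We will show that $\Pee(E_i)\ge ce^{-\gamma'R}-o(1)$. If $\gamma_{\lambda,t}\ge1$, Lemma~\ref{lem:strip} then gives
\[ cRe^{-\gamma'R}-o(1)\le u_{\lambda,t}(R)\le Ce^{-R}. \]
For a large fixed $R$ this forces $e^{(\gamma'-1)R}\ge2$, which proves the lemma.

Translate so that the middle strip is centred at $y=0$. Let $L^+$ be the event that the two outer strips have $t'$-black crossings with endpoints in $\{|x|\le w_0\}$. For a large constant $w_0$, Lemma~\ref{lem:strip} and Harris' inequality give $\Pee(L^+)\ge ce^{-\gamma'R}-o(1)$.

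Consider the \emph{mixed} colouring, which uses $t$ for nuclei with $|y|\le1$ and $t'$ for the others. Let $G^+$ be the event that in this colouring there are, for both signs, the following connected black sets in $\{10a\le\pm y\le3\}$. Each contains a horizontal crossing of $\{|x|\le a,\ 10a\le\pm y\le20a\}$ and a circuit around the segment $\{y=\pm2,\ |x|\le w_0\}$. By RSW, $\Pee(G^+)\ge c$. Together, $D^+,G^+$ and $L^+$ give a $t$-black crossing of the whole strip.

Let $G^-$ be the following event in the $t'$-colouring of $\{|y|\le5a,\ |x|\ge10a\}$. For both signs, white paths cross the middle strip within $\{10a\le\pm x\le20a\}$ and within $\{w\le\pm x\le w+1\}$, and a white path runs along the strip from $\pm x=10a$ to $\pm x=w+1$. In addition, no black path crosses the strip within $\{|x|\ge w\}$. For a large constant $w$, RSW, Lemma~\ref{lem:strip} and Harris' inequality give $\Pee(G^-)\ge c$. Together, $D^-$ and $G^-$ exclude a $t'$-black crossing of the middle strip.

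Split the nuclei into three groups: $N_+$ in $\{|y|>7a\}$, $N_0$ in $\{|y|\le7a,\ |x|\le3a\}$, and the rest $N_-$. By the density estimate in Lemma~\ref{lem:strip}, we change probabilities only by $o(1)$ if we evaluate
\begin{itemize}
\item $D^+$ using $N_0\cup N_+$, and $G^+,L^+$ using $N_+$, all in the mixed colouring;
\item $D^-$ using $N_0\cup N_-$, and $G^-$ using $N_-$, both in the $t'$-colouring.
\end{itemize}
Given $N_0$, the two families are independent. The first consists of increasing events and the second of decreasing ones. Applying Harris' inequality within each family and averaging over $N_0$ gives
\[ \Pee(E_i)\ge\Pee(D^+\cap D^-)\,\Pee(G^+)\,\Pee(L^+)\,\Pee(G^-)-o(1)\ge ce^{-\gamma'R}-o(1). \qedhere \]
\end{proof}

\subsection{Proof of our main result}

We will use Proposition~\ref{prop:compare} in the following form. Suppose $\lambda_n\to\infty$, $t_n\to t$ and $\gamma_{\lambda_n,t_n}\ge\beta$. Let $B,B'$ be unit discs with centres at distance $r\ge3$, and let $W$ be compact. A slight enlargement of a unit disc is covered by a bounded number of unit discs, so~\eqref{eq:gamma} gives
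\begin{equation}\label{eq:moved}
\limsup_{\lambda\to\infty}\Pee_{\lambda,t}(B\lr B'\text{ in }W)\le Ce^{-\beta r},
\end{equation}
with $C$ independent of $r$ and $W$. We first establish the order of magnitude of $1/2-p_c$.

\begin{lemma}\label{lem:order}
We have $0<\liminf_{\lambda\to\infty}t_c(\lambda)\le\limsup_{\lambda\to\infty}t_c(\lambda)<\infty$.
\end{lemma}

\begin{proof}
For the upper bound we use a comparison with $k$-independent percolation, as in~\cite{HM}. Take a maximal $s$-separated subset of $\Haa^2$, and join points at distance at most $3s$. The degrees are bounded uniformly in $s\le1$. Call a point open if a black path joins the disc of radius $s$ around it to distance $1000s$, or if some disc of radius $s$ within distance $2000s$ contains no nucleus. This process is $k$-independent for an absolute constant $k$. So there is an absolute $\zeta>0$ such that all open clusters are finite whenever points are open with probability at most $\zeta$~\cite{LSS}.

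A black path as above implies one of a bounded number of isometric copies of $V_t(10^4s,100s)$. Choose $T$ large, then $s$ small, and put $t=Ts^{-3/4}$. By Lemmas~\ref{lem:flat}(ii) and~\ref{lem:cross}, points are open with probability at most $\zeta$ for all large $\lambda$. An unbounded black cluster would give an infinite open cluster, so $t_c(\lambda)\le t$.

For the lower bound, suppose that $t_c(\lambda_n)\to0$ for some $\lambda_n\to\infty$. Choose $t_n>t_c(\lambda_n)$ with $t_n\to0$. Then $\gamma_{\lambda_n,t_n}\ge1$ by Lemma~\ref{lem:one}. So~\eqref{eq:moved} holds with $t=0$ and $\beta=1$, and by symmetry it holds for both colours.

Work at $p=1/2$. Let $B(h,r)$ be the event that a black path crosses the annulus with radii $h<r$ around a point $o$, and let $B^*(h,r)$ be its white counterpart. If both occur, then an interface, which is both black and white, crosses the annulus. It joins one of $Ce^{h+r}$ pairs of unit discs. By Harris' inequality and~\eqref{eq:moved},
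\[ \limsup_{\lambda\to\infty}\Pee(B(h,r)\cap B^*(h,r))\le Ce^{h+r}e^{-2(r-h)} . \]
The two events are equally likely, so $\limsup_\lambda\Pee(B(h,3h+C))\le2/3$. Disjoint annuli are asymptotically independent, and hence
\begin{equation}\label{eq:noarm}
\lim_{r\to\infty}\limsup_{\lambda\to\infty}\Pee(B(h,r))=0\qquad\text{for every }h.
\end{equation}

On the other hand, by duality and symmetry, with probability at least $1/2$ a black path in the disc of radius $r$ around $o$ joins two given opposite quarters of its boundary. Such a path meets the diameter that bisects the other two quarters. A point of this diameter at distance $j$ from $o$ is at distance at least $r+j-C$ from the given quarters, which are covered by $Ce^r$ unit discs. Summing~\eqref{eq:moved} over these discs and over $j\ge h$ gives
\[ \tfrac12\le\limsup_{\lambda\to\infty}\Pee(B(h,r))+Ce^{-h}. \]
For large $h$ this contradicts~\eqref{eq:noarm}.
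\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $c_*:=\liminf_{\lambda\to\infty}t_c(\lambda)$, which is positive and finite by Lemma~\ref{lem:order}. Fix $t>c_*$. We must show that $t_c(\lambda)\le t$ for all large $\lambda$.

Choose $t_0\in(c_*,t)$ and $\lambda_n\to\infty$ with $t_c(\lambda_n)<t_0$. Lemma~\ref{lem:one} gives $\gamma_{\lambda_n,t_0}\ge1$. By Lemma~\ref{lem:strict} there is $\eta>0$ with $\gamma_{\lambda_n,t}\ge1+\eta$ for all large $n$. So~\eqref{eq:moved} holds with $\beta=1+\eta$.

We can now remove the restriction to $W$. A path from $B$ that leaves the concentric disc of radius $w$ first reaches, within that disc, one of $Ce^w$ unit discs centred on its boundary. By~\eqref{eq:moved} this has limiting probability at most $Ce^{-\eta w}$. Letting $w\to\infty$ gives
\[ \limsup_{\lambda\to\infty}\tau_{\lambda,t}(r)\le Ce^{-(1+\eta)r}. \]
For large $\lambda$ the terms of~\eqref{eq:union} are dominated by the summable sequence $Ce^{-\gamma_0r_{ij}}$. So, by~\eqref{eq:dist} and Lemma~\ref{lem:strip}, every $R\ge1$ satisfies
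\[ \limsup_{\lambda\to\infty}e^{-\gamma_{\lambda,t}(R+1)}\le\limsup_{\lambda\to\infty}u_{\lambda,t}(R)\le Ce^{-(1+\eta)R}. \]
Taking $R$ large shows that $\gamma_{\lambda,t}>1$ for all large $\lambda$. By Lemma~\ref{lem:one} there is then no percolation at $t$, and so $t_c(\lambda)\le t$. Hence $t_c(\lambda)\to c_*$.
\end{proof}

\end{document}
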